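\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\G}{\mathrm G}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\bo}{\beth_{\omega_1}}

\begin{document}
\title{On Shelah's categoricity conjecture for $L_{\omega_1,\omega}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shelah conjectured that a sentence $\psi\in L_{\omega_1,\omega}$ which is categorical in one cardinal $\geq\bo$ is categorical in all of them. With no assumption on the class of models of $\psi$, we prove the following.
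\begin{itemize}
\item If $\diamondsuit_{\aleph_n}$ holds for $1\leq n<\omega$, then the conjecture is true. In particular it holds in $L$.
\item In ZFC, if $\psi$ is categorical in all large enough cardinals, then it is categorical in every cardinal $\geq\bo$.
\item In ZFC, eventual categoricity of $\psi$ is absolute, and it implies amalgamation for the models of size $\geq\bo$.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $\psi$ be a sentence of $L_{\omega_1,\omega}$ in a countable vocabulary. It is \emph{categorical in $\lambda$} if it has exactly one model of size $\lambda$ up to isomorphism.

\begin{problem}
In which cardinals can $\psi$ be categorical?
\end{problem}

For first-order theories the answer is Morley's theorem. For $L_{\omega_1,\omega}$ the following answer was proposed in the 1970s. It is among the questions that motivate the work of Grossberg and Shelah on the infinitary order property \cite[Conjecture 1.3]{GrSh}.

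\begin{conjecture}[Shelah]\label{conj}
If $\psi$ is categorical in some $\lambda\geq\bo$, then it is categorical in every $\mu\geq\bo$.
\end{conjecture}

The bound is the Hanf number of the logic and cannot be lowered. Shelah \cite{Sh87} proved, assuming $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, that categoricity in every $\aleph_n$ implies categoricity everywhere. Transfer from one large cardinal was later obtained from large cardinal axioms \cite{MaSh,ShVa2}, from amalgamation together with further hypotheses \cite{Sh394,GrVa,ShVa2}, and for universal sentences \cite{Va}. Two recent preprints treat arbitrary abstract elementary classes (AECs).

\begin{fact}[\cite{OA1}]\label{oa1}
There is a cardinal $\mu^*$ such that an AEC with countable L\"owenheim--Skolem number which is categorical in one cardinal $\geq\mu^*$ is categorical in all of them.
\end{fact}

\begin{fact}[\cite{OA2}]\label{oa2}
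Under CH, some AEC with countable L\"owenheim--Skolem number is categorical in all large cardinals but not in the Hanf number $\beth_{(2^{\aleph_0})^+}$.
\end{fact}

No value for $\mu^*$ is given in \cite{OA1}, where Conjecture \ref{conj} is recorded as a separate question. (Esp\'{\i}ndola \cite{Es} has announced explicit thresholds for AECs; we do not use that work.) Our results are as follows.

\begin{theorem}\label{mainA}
If $\diamondsuit_{\aleph_n}$ holds for all $1\leq n<\omega$, then Conjecture \ref{conj} is true.
\end{theorem}

\begin{theorem}[ZFC]\label{mainB}
The following are equivalent.
\begin{enumerate}
\item $\psi$ is categorical in all large enough cardinals.
\item $\psi$ is categorical in every $\mu\geq\bo$.
\item $\psi$ has the property {\rm(E)} of Section \ref{sblue}, which is absolute between transitive models of ZFC with the same ordinals.
\end{enumerate}
When they hold, the models of $\psi$ of size $\geq\bo$ have the amalgamation property.
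\end{theorem}

Neither proof uses Fact \ref{oa1}. Together with it, Theorem \ref{mainB} shows in ZFC that categoricity in one cardinal $\geq\mu^*$ implies categoricity in every cardinal $\geq\bo$. The hypothesis of Theorem \ref{mainA} implies CH, so under it the conjecture is true for sentences and, by Fact \ref{oa2}, its analogue for AECs is false. We have not been able to remove the diamonds from Theorem \ref{mainA}. They are used only in Lemma \ref{amalg}.

The plan is to apply stability theory to Ehrenfeucht--Mostowski blueprints instead of to models. A chain of blueprints always yields arbitrarily large models, so categoricity in one large cardinal controls such chains. Property (E) says, roughly, that the saturated blueprints form an excellent class. Sections \ref{sblue} and \ref{scat} derive it from categoricity.

To return to models we have to avoid indiscernibles, since $\bo$ is too small to produce them over uncountable sets. We extract instead infinite-dimensional cubes of submodels, with no homogeneity (Section \ref{sextr}). An argument with free groups (Section \ref{scoord}) shows that such a cube is as good as a blueprint. Section \ref{strans} proves the transfer.

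Section \ref{scubes} is a variant of the theory of independent systems of \cite{Sh87}; see also \cite{ShVa2}. Our paddings play the role of the ultrapowers in \cite{KoSh}. The filling in Lemma \ref{words} follows Moore's proof that simplicial groups are Kan complexes, and a related use of spare independent points occurs in \cite{BHHKK}. The use of minimal types in Section \ref{strans} follows \cite{Sh576,GrVa}.

\medskip\noindent{\bf Notation.}
Fix a countable fragment containing $\psi$ and name each of its formulas by a relation. Let $\K$ be the class of models of $\psi$ so expanded. Its embeddings are elementary for the fragment, and it is closed under directed unions. A \emph{submodel} is a substructure in $\K$. Tuples are finite. For linear orders, $I+J$ is the ordered sum and $I\times J$ is the lexicographic product. The structure $H(\chi)$ carries a well-ordering, so intersections of elementary submodels are elementary.

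\section{Review}

\begin{definition}
A \emph{blueprint} is a functor $X$ from linear orders and embeddings to $\K$ which preserves directed unions and satisfies $|X(I)|\geq|I|$ for infinite $I$. An \emph{order functor} is a functor $F$ from linear orders to linear orders which preserves directed unions. It is a \emph{padding} if it comes with a natural inclusion $Z\subseteq F(Z)$.
\end{definition}

Each element of $X(I)$ has the form $x(\bar\imath)$, with a \emph{term} $x\in X(n)$ and increasing \emph{coordinates} $\bar\imath\in I^n$. We regard $X$ as a structure with sorts $X(n)$, $n<\omega$, whose embeddings are the natural transformations. If $F$ is a padding and $K$ is a linear order, then $X$ is a substructure of the blueprints
\[ XF:Z\mapsto X(F(Z)),\qquad X[K]:Z\mapsto X(K+Z).\]
A tuple of $XF$ is given by terms of $X$ and finitely many elements of $F$. Its \emph{pattern} consists of these terms and the isomorphism type of the subfunctor that those elements generate. The latter is finite information. From now on $\psi$ has a model of size $\geq\bo$, and we fix a countable blueprint $\Phi_0$ \cite{Mo}.

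Let $\N$ be a well-ordered structure with Skolem functions, and let $C\subseteq\N$, where $C$ and the vocabulary have size $\leq\theta$. A set is \emph{$n$-homogeneous over $C$} if its increasing $n$-tuples all have the same type over $C$. Let $ds(\alpha)$ be the tree of finite decreasing sequences below $\alpha$. An \emph{$\alpha$-tree over $C$} is a family of infinite sets $H_\eta$, $\eta\in ds(\alpha)$, decreasing along the tree, with $H_\eta$ being $|\eta|$-homogeneous over $C$. By the Erd\H os--Rado theorem, a set of size $\beth_{\omega\cdot(\alpha+1)}(\theta)$ contains an $\alpha$-tree of sets of size $>\theta$. If $\theta<\bo$, a set of size $\bo$ contains an $\omega_1$-tree.

A coherent sequence of types of $n$-homogeneous sets, $n<\omega$, defines Ehrenfeucht--Mostowski models over $C$. If $\N$ includes an embedding $Y(I)\to X(J)$, with all terms in $C$ and the homogeneous sets inside $I$, this gives an embedding $Y\to XF$.

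\begin{fact}[\cite{Mo}]\label{morley}
Let $X,Y_0,\dots,Y_r$ be blueprints of size $\leq\theta$. Put $h=\bo$ if $\theta=\aleph_0$, and $h=\beth_{(2^\theta)^+}$ otherwise. Suppose that for each $\mu<h$ there are orders $I\subseteq J$ with $|I|\geq\mu$ and embeddings $f_i:Y_i(I)\to X(J)$. Then there are a padding $F$ of size $\leq\theta$ and embeddings $Y_i\to XF$ satisfying every equation between terms that the $f_i$ always satisfy.
\end{fact}

\begin{fact}[Boundedness; see \cite{Ke}]\label{bound}
The order types in an analytic set of well-orderings of $\omega$ are bounded below $\omega_1$.
\end{fact}

So if a configuration involving an $\alpha$-tree exists for every countable $\alpha$, then it exists for an ill-founded $\alpha$ in some countable $\omega$-model of a large finite part of ZFC, containing prescribed reals. Seen from outside, that tree has an infinite branch.

\begin{fact}[{\cite[1.2(4)]{Sh460}}]\label{rgch}
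For every $\lambda\geq\bo$ there are $\sigma<\bo$ and $\mathcal P\subseteq[\lambda]^{<\bo}$ of size $\lambda$ such that every set in $[\lambda]^{<\bo}$ is covered by $\sigma$ members of $\mathcal P$.
\end{fact}

Given a countable structure $U$, name its orbits on tuples by relations. The structures $L_{\infty,\omega}$-equivalent to $U$ form the \emph{atomic class} of $U$. All embeddings in it are elementary. A \emph{filling} of a subset $A$ of a model is a model having $A$ as a substructure. A \emph{type over $A$} means a complete type realized in a filling. A countable set is \emph{good} if there are only countably many types over it. The class is \emph{$\omega$-stable} if $U$ is good.

\begin{fact}[{\cite{Sh87}, \cite[Chapters 18--20]{Ba}, \cite{ShVa1}}]\label{atomic}
In an $\omega$-stable atomic class with uncountable models:
\begin{enumerate}
\item Every type over a model does not split over some finite subset.
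\item If $M$ is a countable model and $\tp(c/Md)$ does not split over some finite subset of $M$, then the same is true of $\tp(d/Mc)$.
\item If $A$ is good, then so is $Ac$ for any tuple $c$ in a filling. Over a good set there is a prime model, and it is the unique countable model atomic over that set.
\end{enumerate}
\end{fact}

A type $p$ over a model which does not split over the tuple $e$ is called \emph{stationary over $e$}. It prescribes a type $p|C$ over every set $C\supseteq e$. Parts 1 and 2 give:
\begin{quote}
(W) If $e\in M_0\subseteq M_1\subseteq\cdots$ are models and $c_i\in M_{i+1}$ realizes $p|M_i$, then for every tuple $d$ almost all $c_i$ realize $p|ed$.
\end{quote}
Every model containing $e$ contains such a sequence, since all countable models containing $e$ are isomorphic over $e$.

\section{Free cubes}\label{scubes}

In this section we work in an $\omega$-stable atomic class.

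\begin{definition}
Fix a linearly ordered set of \emph{directions}. A \emph{cube} is an increasing family $\vec X=(X_u)$ of models indexed by the finite sets of directions. Put $\partial_u=\bigcup_{v\subsetneq u}X_v$. An \emph{$n$-cube} has the set of directions $n$, \emph{top} $X_n$ and \emph{boundary} $\partial_n$.
\begin{enumerate}
\item $\vec X$ is \emph{free} if the following holds for every direction $j$ and all finite sets $t<j<w$. Given tuples $b\in X_{t\cup w}$ and $a_u\in X_{u\cup\{j\}\cup w}$ for $u\subseteq t$, there are $a'_u\in X_{u\cup w}$ with the same joint type over $b$.
\item $\vec X$ is \emph{$\theta$-full} if each $X_u$ has size $\theta$ and realizes $p|\partial_uCe$ whenever $p$ is stationary over $e\in X_u$ and $C\in[X_u]^{<\theta}$. It is \emph{weakly full} if this holds for finite $C$, whatever the sizes.
\item $\G(m)$ says that for $n\leq m$ the boundary of every free $\aleph_0$-full $n$-cube is good. We read $\G(1)$ as $\omega$-stability.
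\end{enumerate}
\end{definition}

Freeness is defined in the same way for cubes of linear orders, using order types. It implies $X_u\cap X_v=X_{u\cap v}$. A free $n$-cube of models stays free when its top is replaced by another filling of its boundary. A pair $(\vec X,\vec Y)$ of $n$-cubes with $X_u\subseteq Y_u$ is regarded as an $(n+1)$-cube, the new direction being last.

\begin{lemma}\label{base}
\begin{enumerate}
\item Assume $\G(n)$. In a free weakly full $n$-cube, the type of a tuple $c$ over the boundary does not split over some finite subset.
\item Assume $\G(n+1)$, let $(\vec X^*,\vec X)$ be a free weakly full $(n+1)$-cube, and compute $\partial_u$ in $\vec X$. For each tuple $d\in X_u$ there is a tuple $y_d\in X^*_u$ such that, for $c,e,y\in X_u^*$ and $p$ stationary over $e$, if $c$ realizes $p|\partial_ueyy_d$ then $c$ realizes $p|\partial_ueyd$.
\end{enumerate}
\end{lemma}
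\begin{proof}
1. Passing to an elementary subcube, we may assume the cube is countable. Let $M\subseteq X_n$ be prime over $\partial_n$. Then $\tp(c/M)$ does not split over some $e$, and $\tp(e/\partial_n)$ is isolated over some $a\in\partial_n$. Tuples of $\partial_n$ with the same type over $a$ have the same type over $e$, hence over $c$.

2. By part 1, $\tp(d/X_u^*\partial_u)$ does not split over some $y_da_d$ with $y_d\in X_u^*$ and $a_d\in\partial_u$. Given $a\in\partial_u$, use (W) to find $c^*\in X_u^*$ realizing $p|eyy_da_dad$. Then $ceya$ and $c^*eya$ have the same type over $y_da_d$, hence over $d$.
\end{proof}

\begin{lemma}\label{resolve}
Assume $\G(n+1)$.
\begin{enumerate}
\item Let $\vec X$ be a free $\theta$-full $n$-cube. Let $\vec X\in\fB\in\fB'$, where $\fB,\fB'\prec H(\chi)$ have size $\nu<\theta$ and include $\nu$. Then $(\vec X\cap\fB,\vec X\cap\fB')$ is free and $\nu$-full.
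\item Let $(\vec X_\xi)_{\xi\leq\delta}$, $\delta<\theta^+$, be a continuous chain of $n$-cubes whose successive pairs are free and $\theta$-full. Then $\vec X_\delta$ is free and $\theta$-full. If $\theta=\aleph_0$, then $\G(n+1)$ is not needed.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Freeness follows from elementarity. Let $D=X_u\cap\fB$ and $e,C\subseteq X_u\cap\fB'$ with $|C|<\nu$. We realize $p|\partial_uDCe$ in $\fB'$. The lower vertices are treated in the same way, with $D=\emptyset$ and $\fB$ for $\fB'$.

For finite $C$ use elementarity. Otherwise put $\sigma=|C|^+$. As the union of a chain of length $\sigma$ we find an elementary subcube $\vec X^*\in\fB'$ of size $|D|+\sigma$, containing $De$, such that $X_u^*$ realizes $p|\partial_uDC'e$ for every $C'\in[X_u^*]^{<\sigma}$. Then $\vec X^*\subseteq\fB'$, and $(\vec X^*,\vec X)$ is free and weakly full. Take $C'=\bigcup\{y_d:d\in C^{<\omega}\}$ and apply Lemma \ref{base}.

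2. Clearly $(\vec X_\xi,\vec X_\delta)$ is free. So if $e,C\subseteq X_{\xi,u}$, a tuple of $X_{\xi,u}$ realizing $p|\partial_{\xi,u}Ce$ also realizes $p|\partial_{\delta,u}Ce$. It follows that $(\vec X_\xi,\vec X_\delta)$ is weakly full. Given $e\in X_{\xi,u}$ and an infinite $C\in[X_{\delta,u}]^{<\theta}$, apply Lemma \ref{base} as in part 1, with $\vec X^*=\vec X_\xi$.
\end{proof}

\begin{theorem}\label{unique}
Assume $\G(m)$. Let $\vec X,\vec X'$ be free $\aleph_k$-full $n$-cubes. Let $f$ be the union of compatible isomorphisms $X_u\to X'_u$ for $u\neq n$.
\begin{enumerate}
\item If $n\leq m+1$, then $f$ is elementary.
\item If $n+k\leq m$, then $f$, and every elementary extension of $f$ by one tuple, extends to an isomorphism $X_n\to X'_n$.
\end{enumerate}
If $\G(m)$ holds for all $m$, both statements hold for $\theta$-full cubes, for every $\theta$.
\end{theorem}
\begin{proof}
1. We use induction on $n$. Write the boundary as $Y\cup A_1$. Here $Y$ is the top of the lower face in the last direction, and $A_0\subseteq A_1$ are the boundaries of the lower and upper faces. The map $f$ is elementary on $Y$ and on $A_1$. Let $y\in Y$ and $a\in A_1$. By Lemma \ref{base}, $\tp(y/A_0)$ does not split over some $b$. By freeness there are $a_0,a_0'\in A_0$ such that $a_0$ has the type of $a$ over $yb$, and $fa_0'$ has the type of $fa$ over $f(yb)$. Then $a_0$ and $a_0'$ have the same type over $b$, hence over $y$. So $\tp(ya)=\tp(ya_0')=\tp(fy,fa)$.

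2. For countable cubes it suffices to show that $X_n$ realizes every type over $\partial_nc$, for each $c\in X_n$. Let $d$ realize such a type in some filling, and take $M$ prime over $\partial_nc$ inside that filling. Then $p=\tp(d/M)$ is stationary over some $e$. Realize the isolated type $\tp(e/\partial_nc)$ by $e'\in X_n$, and then realize the corresponding type $p|\partial_nce'$.

For uncountable $\theta$, take a continuous $\in$-chain $(\fB_i)_{i<\theta}$ containing the data, with $|\fB_i|=|i|+\aleph_0\subseteq\fB_i$. Define the isomorphism on $X_n\cap\fB_i$ by induction on $i$. By Lemma \ref{resolve}, the successor step is an instance of the theorem for $(n+1)$-cubes of smaller size.
\end{proof}

Working vertex by vertex, we see that the free $\aleph_k$-full $n$-cube is unique if $n+k\leq m$, and that its boundary is unique if $n+k\leq m+1$.

\section{The class of blueprints}\label{sblue}

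Property (E) has three clauses. The first is:
\begin{quote}
(E1) There is a countable blueprint. If $X,Y$ are countable blueprints, then $Y$ embeds in $XF$ for some countable padding $F$. If $X\subseteq Y$ and $a$ is a tuple of $X$, the embedding can be chosen to fix $a$.
\end{quote}
Assume (E1). Say that tuples $a\in X$ and $b\in Y$ have the same \emph{type} if some embedding $Y\to XF$ sends $b$ to $a$. This is an equivalence relation, and embeddings preserve types. In an uncountable blueprint, types are computed in countable sub-blueprints. Two tuples of the same type are identified in a common extension. Hence the type of a tuple of $XF$ or $X[K]$ depends only on the type of its terms in $X$ and on the order data. In particular, patterns determine types.

There are only countably many finitely generated paddings, and $F_1F_2$ contains both $F_1$ and $F_2$. So some countable padding $F^*$ contains them all. Let $R_0$ be the union of $F^*\subseteq F^*F^*\subseteq\cdots$, with new factors added on the right, and put $R(Z)=R_0(Z)\times\mathbb Q$. For every blueprint $X$, the blueprint $XR$ realizes all types over its finite subsets. By back and forth, there is a unique countable blueprint $U$ with this property, and its orbits are the types. Let $\B$ be the atomic class of $U$. Thus $XR\in\B$ for every $X$.

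\begin{lemma}
If $X\in\B$, then $X[K]\in\B$.
\end{lemma}
\begin{proof}
We may assume that $X$ is countable and $K=\{k\}$. Let $F$ be a countable padding. Let $F^-(Z)$ be the set of elements of $F(Z)$ lying below $k$ in $F(K+Z)$. Form $F'(V)$ from $F(V)$ by inserting a copy of $F^-(V_{>v})$ just after each $v\in V$. Then $K+F(Z)$ embeds naturally in $F'(K+Z)$ over $K+Z$, so $X[K]F\subseteq(XF')[K]$. Now $XF'$ embeds in $X$ over any given tuple. Hence $X[K]F$ embeds in $X[K]$ over any given tuple.
\end{proof}

The other two clauses are:
\begin{quote}
(E2) $\B$ is $\omega$-stable. For each $p$ stationary over $e\in U$ there is $c\in U[1]$ whose copy $c(k)\in U[K]$ realizes $p|U[K\setminus\{k\}]$, for every order $K$ and every $k\in K$.

(E3) $\B$ satisfies $\G(m)$ for all $m$.
\end{quote}
Here $c$ is itself a tuple of $U$, in higher sorts, and the stated property depends only on the type of $ec$. So it holds in every model of $\B$ containing $ec$.

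\begin{lemma}\label{pad}
Assume {\rm(E1)} and {\rm(E2)}. Let $(X_u)$ be a free cube in $\B$ and $(K_u)$ a free cube of orders, all of size $\leq\theta$. Suppose that every final segment of $K_u$ has $\theta$ points outside $\bigcup_{v\subsetneq u}K_v$. Then $(X_u[K_u])$ is free and $\theta$-full.
\end{lemma}
\begin{proof}
For freeness, reflect the terms and the coordinates separately. Given $p,e,C$ at the vertex $u$, choose $c$ as in (E2) for a model $X_u[K']\ni e$ with $K'$ finite. Take $k>K'$ outside the smaller $K_v$ and outside the coordinates of $C$. Then $c(k)$ realizes $p|X_u[K_u\setminus\{k\}]$.
\end{proof}

The main example is a \emph{densely coloured} order $K$. Its points are coloured by the finite sets of directions, it has no endpoints, each colour occurs $\theta$ times in each interval, and $K_u$ is the set of points with colour $\subseteq u$. Then $(U[K_u])$ is free for every ordering of the directions. If $(X_u)$ is a free cube of arbitrary blueprints, the lemma applies to $(X_uR)$.

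A filling $Y$ of the boundary of $(X_u)$ gives a filling $Y[K]$ of the boundary of $(X_u[K_u])$. So under (E) \emph{the boundary of every countable free $n$-cube in $\B$ is good}.

Clause (E1) is $\Pi^1_2$. Given (E1), the other clauses say that certain countable lists contain all types over certain countable sets, together with arithmetic conditions on these lists. So (E) is absolute, by Shoenfield's theorem.

\section{Categoricity implies (E)}\label{scat}

In this section $\psi$ is categorical in some $\lambda\geq\bo$.

\begin{lemma}
{\rm(E1)} holds.
\end{lemma}
\begin{proof}
Since $Y(\lambda)\cong X(\lambda)$, Fact \ref{morley} gives an embedding $Y\to XF$.

For the last clause, build models $M_0\subseteq M_1\subseteq\cdots$ of size $\lambda$. On $M_n$ take a family $\mathcal P_n$ as in Fact \ref{rgch}, increasing with $n$ and closed under finite unions. Arrange that a quantifier-free type in $<\bo$ variables over a member of $\mathcal P_n$ is realized in $M_{n+1}$ if it is realized in some extension of $M_{n+1}$. There are only $\lambda$ such types. Identify $\bigcup_nM_n$ with $X(\lambda)$.

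Let $X\subseteq Y$ and $a\in X(r)$. For $\theta<\bo$, the tuples $a(s)$ with $s\in[\theta]^r$ are covered by $\sigma$ members of $\bigcup_n\mathcal P_n$. By the Erd\H os--Rado theorem there are sets $H\subseteq\lambda$, of sizes unbounded in $\bo$, such that all $a(s)$ with $s\in[H]^r$ lie in a single member. Then $Y(H)\subseteq Y(\lambda)$ embeds in $X(\lambda)$ over these $a(s)$. Apply Fact \ref{morley}.
\end{proof}

\begin{lemma}\label{stab}
If the countable models of $\B$ have amalgamation, then {\rm(E2)} holds.
\end{lemma}
\begin{proof}
\emph{Stability.} Otherwise some $Y\supseteq U$ of size $\aleph_1$ contains tuples $c_\xi$, $\xi<\omega_1$, with distinct types over $U$. We may assume that they lie in one sort $Y(n)$. Fix an isomorphism $f:Y(\lambda)\to\Phi_0(\lambda)$, and consider trees in $\lambda$ over all terms. Say that a tree is \emph{pinned} at $s\in[\lambda]^n$ if each $H_\eta$ contains $s$ and has infinitely many points in each interval determined by $s$.

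We claim that a set $H$ of size $\beth_{\omega\cdot(\alpha+1)}(\aleph_1)$ is the root of a pinned $\alpha$-tree in which $H_\eta$ is $(r+|\eta|)$-homogeneous, provided $H$ is $r$-homogeneous. Use induction on $\alpha$. If the claim fails, colour each $s$ with infinite intervals by some $\beta<\alpha$ for which no $(r+1)$-homogeneous subset of $H$ is the root of such a $\beta$-tree pinned at $s$. Take a monochromatic $(r+1)$-homogeneous subset of size $\beth_{\omega\cdot\alpha}(\aleph_1)$. The induction hypothesis applied to it gives a contradiction.

Take a pinned $\alpha$-tree of countable sets with a $2n$-homogeneous root $H$. The coordinates of $f(U(H))$ form a countable set of ordinals, which has only countably many cuts. So for some $\xi\neq\zeta$, the tuples $f(c_\xi(s))$ and $f(c_\zeta(s))$ have the same terms and the same order type over this set, and $c_\xi,c_\zeta$ have the same pattern on $H$. By Fact \ref{bound} we get a countable $Y'\supseteq U$ inside some $\Phi_0F$, with tuples $c,c'$ of distinct types over $U$, such that $cu$ and $c'u$ have the same pattern for every $u\in U$. This is impossible.

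\emph{The second clause.} Take a chain $(Y_\xi)_{\xi<\omega_1}$ with $c_\xi\in Y_{\xi+1}$ realizing $p|Y_\xi$, and $f$ as above. On a sufficiently homogeneous root, infinitely many $f(c_\xi)$ have the same terms. Fact \ref{bound} therefore gives a sequence as in (W) inside some $\Phi_0F$, with $c_i=x(\bar f_i)$ for a fixed $x$.

Fix a nonprincipal ultrafilter on $\omega$. For an order $V$, let $F_V$ be generated by $F$ and tuples $\bar f_v$, $v\in V$. For $v_1<\dots<v_r$, the pattern of $\bar f_{v_1},\dots,\bar f_{v_r}$ over a finite part of $F$ is that of $\bar f_{i_1},\dots,\bar f_{i_r}$ for almost all $i_1$, \dots, almost all $i_r$. By (W), $c_v=x(\bar f_v)$ realizes $p|\Phi_0F_{V_{<v}}R$.

Put $X'(Z)=\Phi_0(F_Z(Z))$ and $X=X'R\cong U$. Then $X[K]\supseteq\Phi_0F_K$, and $c_k=c(k)$ for a single $c\in X[1]$. Let $d\in X[K\setminus\{k\}]$, and replace $k$ by an increasing sequence $(k_i)_{i<\omega}$. All $c(k_i)$ have the type of $c(k)$ over $ed$. By (W) this type is $p|ed$.
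\end{proof}

\begin{lemma}\label{amalg}
Assume either {\rm(a)} $\diamondsuit_{\aleph_n}$ for all $n\geq1$, or {\rm(b)} that $\psi$ is categorical in all large cardinals. Let $m=0$ and $A=U$; or let $m\geq1$, assume {\rm(E2)} and $\G(m)$, and let $A$ be the boundary of a free $\aleph_0$-full $(m+1)$-cube. Then any two countable fillings of $A$ can be amalgamated over $A$.
\end{lemma}
\begin{proof}
Let $A^n$ be the boundary of the free $\aleph_{m+1-n}$-full $n$-cube, so that $A^{m+1}=A$ and $A^0=\emptyset$. Fillings of $A^n$ will have size $\aleph_{m+1-n}$.

Fix $n\leq m$ and put $\theta=\aleph_{m-n}$. Let $K$ be of size $\theta$ and densely coloured by subsets of $n$, and let $L_\xi$ be the sum of $1+\xi$ copies of $K$. For $\xi\leq\theta^+$, the $n$-cube $(U[L_{\xi,u}])$ has a top $T_\xi$ and a boundary $A_\xi$. By Lemma \ref{pad}, $T_\xi\cup A_{\xi+1}\cong A^{n+1}$ and $A_{\theta^+}\cong A^n$.

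We can build other fillings $Y=\bigcup_{\xi<\theta^+}Y_\xi$ of $A_{\theta^+}$. Given $Y_\xi\cong T_\xi$ over $A_\xi$, the set $Y_\xi\cup A_{\xi+1}$ becomes a copy of $A^{n+1}$. Choose any filling $Y'$ of it and let $Y_{\xi+1}=Y'[K]$. At limits take unions. By Lemma \ref{resolve} and Theorem \ref{unique}, $Y_\xi\cong T_\xi$ over $A_\xi$ at every stage. For $m=0$ this uses only the uniqueness of $U$.

\emph{Case} (a). An \emph{$\alpha$-approximation} of a boundary or a model $A'$ consists of a countable order $S$, infinite sets $H_\eta\subseteq S$ decreasing along $ds(\alpha)$, a well-order $J$, and an expression $x(\bar\jmath)$ in $\Phi_0(J)$ for each pair $(a,s)$ with $a\in A'(r)$ and $s\in[S]^r$. We require two things.
\begin{itemize}
\item The map $a(s)\mapsto x(\bar\jmath)$ is an embedding on each constituent model of $A'$.
\item For $s,s'\subseteq H_\eta$ with $|s\cup s'|\leq|\eta|$, the terms of $(a,s)$ and $(a',s')$ and the joint order type of their coordinates depend only on $a$, $a'$ and the order type of $(s,s')$.
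\end{itemize}
An infinite branch would give embeddings into some $\Phi_0F$. Call $A^n$ \emph{bad} if each $\alpha$-approximation of it fails to extend to some filling, where $J$ is allowed to grow.

Suppose that $Y^0,Y^1$ cannot be amalgamated over $A$. Order functors $F^0,F^1\supseteq F$ can be amalgamated: evaluate at $\mathbb Q$, and put a new point of $F^1$ below a new point of $F^0$ only when a point of $F$ forces this. So by Fact \ref{bound} there is $\alpha$ such that no $\alpha$-approximation of $A$ extends to both $Y^0$ and $Y^1$. For this $\alpha$, $A^{m+1}$ is bad.

We show that if $A^{n+1}$ is bad then so is $A^n$. Fix an approximation of $A_{\theta^+}$, with well-order $J$. An extension of it to $Y$ is described by the expressions for the elements of $Y$, the order on the new coordinates, and the least point of $J\cup\{\infty\}$ above each new coordinate. Use $\diamondsuit_{\theta^+}$ to guess the restriction of this description to $Y_\delta$. When the guess and the given approximation together define an approximation of $Y_\delta\cup A_{\delta+1}$, choose a filling $Y'$ to which it does not extend. Any extension to $Y$ would be guessed at some $\delta$, so there is none.

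For $n=0$ we guess $S$ and the sets $H_\eta$ as well. We obtain $Y\in\B$ of size $\aleph_{m+1}$ with no $\alpha$-approximation at all. But $Y(\lambda)\cong\Phi_0(\lambda)$, and an $\alpha$-tree in $\lambda$ provides one.

\emph{Case} (b). Take a regular $\sigma\geq\beth_{(2^{\aleph_\omega})^+}$ and a categoricity cardinal $\lambda=\lambda^\sigma$. Some model of size $\lambda$, and hence every one, realizes each quantifier-free type in $\sigma$ variables over $\sigma$ parameters that is realized in an extension. Let $X\subseteq Y$ be blueprints of size $<\aleph_\omega$, and let $\sigma^*$ be the reverse of $\sigma$. Then $Y(\sigma^*)$ embeds in $X(\sigma^*+\lambda)$ over $X(\sigma^*)$. Restrict to the ordinals closed under the coordinate functions and apply Fact \ref{morley}. We get
\begin{equation}\label{nice}
Y\to XF\text{ over }X,\quad\text{where } L+F(Z)\subseteq F(L+Z)\text{ for all }L,Z.
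\end{equation}
In particular, any two fillings of the model $A^1$ can be amalgamated.

Suppose this holds for $A^n$, where $1\leq n\leq m$, and let $Y'$ be a filling of $T_0\cup A_1$. At each stage of the construction choose an isomorphism of cubes $(T_0,A_0)\to(Y_\xi,A_\xi)$. It extends functorially to $T_1\to Y_\xi[K]$, taking $A_1$ onto $A_{\xi+1}$. Use it to transport $Y'$. By the induction hypothesis and (\ref{nice}), the resulting $Y$ embeds in some $T_{\theta^+}F$ over $A_{\theta^+}$.

Choose $\delta$ with $Y_\delta\subseteq T_\delta F$, and write $L_{\theta^+}=L_\delta+K+L'$. Then
\[ Y_{\delta+1}(Z)\subseteq U(L_\delta+K+L'+F(Z)),\qquad Y_\delta[K](Z)\subseteq U(L_\delta+F(K+Z)).\]
Both embed in $U(L_\delta+F(K+L'+Z))$, and the embeddings agree on $Y_\delta\cup A_{\delta+1}$. So every filling of $T_0\cup A_1$ can be amalgamated with $T_1$. By (\ref{nice}), any two can be amalgamated with each other.
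\end{proof}

\begin{corollary}\label{getE}
Under {\rm(a)} or {\rm(b)}, $\psi$ has property {\rm(E)}.
\end{corollary}
\begin{proof}
The case $m=0$ and Lemma \ref{stab} give (E2). Given $\G(m)$, every type over $A$ extends to a type over one fixed countable filling. By $\omega$-stability, $\G(m+1)$ follows.
\end{proof}

\section{Coordinates}\label{scoord}

From now on we work in ZFC and assume only (E).

Let $D(I)=\omega\times[(I+1)\times\mathbb Q]^{<\omega}$, where finite sets are compared at their largest difference. For finite $s$, the cube $(D(t))_{t\subseteq s}$ is free: to eliminate $j$, move the points used in the block $\{j\}\times\mathbb Q$ to the far left of the next available block. Put
\[\Theta(I)=U[D(I)],\qquad \Phi(I)=\Theta(I)(\emptyset)=U(D(I)).\]
Then $\Phi$ is a blueprint. By Lemma \ref{pad}, $(\Theta(t))_{t\subseteq s}$ is free and $\aleph_0$-full. By uniqueness it is free for every ordering of $s$.

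A \emph{lift} of an injection $\pi:I\to I'$, not necessarily increasing, is an embedding $\Theta(I)\to\Theta(I')$ which maps $\Theta(s)$ onto $\Theta(\pi s)$ for each finite $s$. Theorem \ref{unique} and induction on $|s|$ show that \emph{every injection has a lift, extending any given lift of a restriction}. Lifts act on the models $\Phi(I)$. In particular a cube $(\Theta(J_u))$ defined by a colouring of $J$ depends only on the sizes of the colour classes. It is free and $\theta$-full when they all have size $\theta$.

Let $J$ be an order coloured by finite subsets of $\omega$. It is \emph{balanced} if each colour class is infinite of size $|J|$. Let $W_J$ be the model $\Phi(J)$ with predicates for the $\Phi(J_s)$, $s\in[\omega]^{<\omega}$. Let $\W$ be the atomic class of $W_J$ for countable balanced $J$. Using lifts we see that $W_J\in\W$ for every balanced $J$, and that the type of a tuple depends only on its terms and the colours of its coordinates. So $W_J\prec W_{J'}$ for balanced $J\subseteq J'$.

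The next lemma restores homogeneity to an automorphism of an infinite cube.

\begin{lemma}\label{words}
Let $Q$ be a blueprint, and let $g$ be an automorphism of $Q(\mathbb Q)$ preserving $Q(s)$ for every finite $s$. Then $g$ extends to an automorphism $\hat g$ of the blueprint $Z\mapsto Q(Z+\mathbb Q)$ preserving each $Q(Z+s)$. On $Q(n+s)\cong Q(m)$, where $m=n+|s|$, the map $\hat g$ is a group word in the copies of the maps $g|Q(t)$, $t\in[\mathbb Q]^m$. The word depends only on $n$ and $s$.
\end{lemma}
\begin{proof}
Let $\Gamma_m$ be the free group on the increasing $m$-tuples of rationals. Let $d_i:\Gamma_m\to\Gamma_{m-1}$ delete entry $i$. We claim that if $x_0,\dots,x_{m-1}\in\Gamma_{m-1}$ satisfy $d_ix_j=d_{j-1}x_i$ for $i<j$, then some $x\in\Gamma_m$ has $d_ix=x_i$ for all $i$.

Suppose $d_jx=x_j$ for all $j>i$, and put $y=(d_ix)^{-1}x_i$. Then $d_{j-1}y=1$ for $j>i$. Let $\sigma$ insert a new entry at position $i$ in each tuple $t$ occurring in $y$. The entry is $t_{i-1}+\varepsilon$ for one small $\varepsilon$ if $i>0$, and one very negative rational if $i=0$. Then $d_i\sigma y=y$, and $d_j\sigma y=\sigma d_{j-1}y=1$ for $j>i$. So $x\cdot\sigma y$ is correct for all $j\geq i$. Downward induction on $i$ proves the claim.

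By the claim, choose words $w(n,s)\in\Gamma_{n+|s|}$ by induction on $n+|s|$. We require that $w(0,s)=s$, that deleting one of the first $n$ entries gives $w(n-1,s)$, and that deleting the entry of $q\in s$ gives $w(n,s\setminus\{q\})$. Substituting $g|Q(t)$ for each $t$ gives automorphisms compatible with all inclusions.
\end{proof}

\begin{theorem}\label{Wexc}
$\W$ satisfies $\G(m)$ for all $m$. Let $p$ be stationary over $e\in W_J$, with $J$ balanced. Then $p|W_J$ is realized in $W_{J\cup\bar\jmath}$ for any tuple $\bar\jmath$ of new points of suitable colours, and such a realization realizes $p|W_{J'}$ for every $J'\supseteq J$ disjoint from $\bar\jmath$.
\end{theorem}
\begin{proof}
Identify the directions with $\mathbb Q$. Let $L$ be countable and densely coloured by subsets of $n$. Put
\[Q_u(V)=\Phi(L_u\times D(V)),\qquad \Psi_{u,s}(Z)=Q_u(Z+s).\]
Let $\Psi_u$ be the cube of blueprints $(\Psi_{u,s})_s$, viewed as one structure. It is a free cube, by the same movement of blocks as above. Its sort $0$ is a model $W_u\in\W$. Let $\mathcal V$ be the atomic class of $\Psi_n$. As $L$ is densely coloured, $(\Psi_u)_u$ is a free $n$-cube in $\mathcal V$ and $(W_u)_u$ is a free $n$-cube in $\W$. Call their boundaries $\partial\Psi$ and $\partial W$.

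By Lemma \ref{words}, every automorphism $g$ of $W_n$ extends to an automorphism $\hat g$ of $\Psi_n$. So $\W$-types determine $\mathcal V$-types. Let $e$ be a tuple of $\partial\Psi$, and let $a\in\partial W$ list the copies of its entries in the models $Q_n(t)$, for $t$ occurring in the relevant words. If $g$ fixes $a$, then $\hat g$ fixes $e$. Hence $\tp(e/a)$ isolates $\tp(e/W_n)$. Indeed, if an automorphism $h$ of $\Psi_n$ fixes $a$ and $g=h|W_n$, then $h\hat g^{-1}$ fixes $W_n$ and sends $e$ to $he$. So $\partial\Psi$ is atomic over $\partial W$.

Let $W'$ be a countable filling of $\partial W$. It is the sort $0$ of some $\Psi'\cong\Psi_n$. By atomicity, $\partial\Psi$ embeds elementarily in $\Psi'$ over $\partial W$. We now have two cubes of blueprints with directions $\mathbb Q+n$, one with $\Psi_n$ and one with $\Psi'$ at $u=n$. Both are free. Apply $R[K_{u,s}]$ to both, with $K$ countable and densely coloured. By Lemma \ref{pad} and Theorem \ref{unique}, the results are isomorphic over the vertices with $u\neq n$.

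In sort $0$, this operation only adds coordinates to $W_n$, so it gives an elementary extension $W_n^+$. The same holds for $W'$, as $\Psi'\cong\Psi_n$. Thus $W'$ embeds elementarily in $W_n^+$ over $\partial W$, and $\partial W$ is good.

The case $n=1$ shows that $\W$ is $\omega$-stable and that all types over $W_\emptyset$ are realized by adding coordinates. The assertion on $p$ follows, since a lift can move any finitely many further coordinates into the base while fixing the realization. Hence $(W_u)$ is $\aleph_0$-full. By induction and Theorem \ref{unique}, the boundary of every free $\aleph_0$-full $n$-cube is isomorphic to $\partial W$.
\end{proof}

We call a realization as in the theorem \emph{free, with new coordinates $\bar\jmath$}. This property depends only on terms and colours. It follows that $W_J$, and the pair $(W_J,W_{J\cup K})$, are $\theta$-full when $J$ and $K$ are disjoint and balanced of size $\theta$.

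\section{Extracting infinite cubes}\label{sextr}

Let $\N=\bigcup_{k<\omega}\N_k$ be the union of an elementary chain of Skolemized structures. Suppose $\N$ includes a model $\Phi(I)$, with its terms and coordinates, and a submodel $B$ of it. Suppose we are given, for each $k$, an $\alpha$-tree over $\N_k$ of subsets of $B\cap\N_{k+1}$ of size $>\beth_\omega(\theta)$.

A \emph{tower} is a sequence $\fB_0,\dots,\fB_n\prec H(\chi)$ of models containing these data, such that
\[\theta\leq|\fB_0|<\dots<|\fB_n|<\beth_\omega(\theta),\qquad|\fB_j|+1\subseteq\fB_j,\qquad\fB_j\in\fB_i\ \text{ for } i<j.\]
The \emph{colour} of $x\in\fB_n$ is $\{j<n:x\notin\fB_j\}$. The ordinal $\fB_j\cap|\fB_j|^+$ has colour $\{j\}$. Coding tuples of ordinals, we see that a set of size $\geq\beth_\omega(\theta)$ belonging to all $\fB_j$ has at least $\theta$ points of each colour $s\subseteq n$. The \emph{label} of a tuple of $\Phi(I)\cap\fB_n$ is the $\W$-type given by its terms and colours.

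\begin{lemma}\label{label}
There is $\alpha^*<\omega_1$ such that the following holds whenever $\alpha=\alpha^*$. For every tower and all tuples $e\in B\cap\fB_n$ and $c\in\Phi(I)\cap\fB_n$, there is $c'\in B\cap\fB_n$ such that $ec'$ and $ec$ have the same label. The same $\alpha^*$ works in every forcing extension.
\end{lemma}
\begin{proof}
By Fact \ref{bound} and $\Sigma^1_1$ absoluteness, it suffices to prove the conclusion in a countable $\omega$-model in which $\alpha$ is ill-founded. Choose $k$ with $e,c\in\N_k$, and a branch through the $k$th tree. For finite $s\subseteq\omega$, take the Skolem hull of indiscernibles $Z$ and of the points of $\N_k\cap\fB_n$ with colour $\subseteq s$. Let $X_s(Z)$ be its $B$-part and $F_s(Z)$ its $I$-part.

The inclusions $X_s\subseteq\Phi F_s$ form a cube of blueprints with an additional direction $*$. Order the directions as $*,n-1,\dots,0,n,n+1,\dots$. The cube is free. For $j<n$ and $w\subseteq j$, this follows from the elementarity of $\fB_j\cap\bigcap_{i\in j\setminus w}\fB_i$. That model has the $\fB_l$ for $l>j$ and the sets $H_\eta$ as elements, so parameters can be reflected into it without changing patterns.

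Apply $R[K_s]$, with $K$ countable and densely coloured. By Lemma \ref{pad} and Theorem \ref{unique}, the result is isomorphic to a cube $(\Theta(J_s))$. So $X^1=(X_s(R(K_s)))_s$ is in $\W$ and is elementary in $(\Phi(J^2_s))_s$, where $J^2_s=F_s(R(K_{s\cup\{*\}}))$. Put $J^1_s=F_s(R(K_s))$. These orders form a free cube, so they come from balanced coloured sets $J^1\subseteq J^2$. Hence $X^1\prec W_{J^1}$. Choose $c'\in X^1$ with the type of $c$ over $e$.

Write $c'$ as a Skolem term in $b\in\N_k\cap\fB_n$ and $\bar z\in R(K_n)$. For $\eta$ far along the branch, replace $\bar z$ by points of $H_\eta\cap\fB_n$ with the same order and colours, leaving infinitely many points of colour $\emptyset$ in each gap. This gives a tuple of $B\cap\fB_n$.

It remains to check that each coordinate $f(b,\bar z)$ keeps its colour. In both settings, its colour omits $j$ exactly when it equals some $f'(b',\bar z')$ in which the colours of $b'$ and $\bar z'$ omit $j$. In $H_\eta$ this holds by the elementarity of $\fB_j\cap\fB_n$, even with $f'=f$. By indiscernibility, the points of $\bar z'\setminus\bar z$ in such an equation may be replaced by any others in the same position relative to $\bar z\cap\bar z'$. Both settings have such points whose colour omits $j$. So the condition depends only on $f$, $b$ and the colours of $\bar z$.
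\end{proof}

Put $\theta^\#=\beth_{\omega\cdot(\alpha^*+3)}(\beth_\omega(\theta))$. Note that $\theta<\bo$ implies $\theta^\#<\bo$.

\begin{lemma}\label{extract}
Let $\N$ be a Skolemized structure in a vocabulary of size $\leq\theta$, and let $C\in[\N]^{\leq\theta}$. There is a structure $\N^*$, coloured by finite subsets of $\omega$, with the following properties.
\begin{enumerate}
\item $\N^*$ is the union of an $\omega$-chain of \emph{stages}, each isomorphic over $C$ to an elementary substructure of $\N$ of size $\theta$.
\item $C$ has colour $\emptyset$, and for each $s$ the points with colour $\subseteq s$ form an elementary substructure.
\item Every predicate of size $\geq\theta^\#$ in $\N$ is balanced of size $\theta$ in $\N^*$.
\item Suppose $\N$ includes a model $B$ of size $\geq\theta^\#$ and finitely many embeddings $B'\to\Phi(I)$ of models $B'\supseteq B$. Then each $B'^*$ is a $\theta$-full model of $\W$, and each $B'^*\to W_{I^*}$ is elementary.
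\end{enumerate}
\end{lemma}
\begin{proof}
Shrinking $\N$, we may assume that it is a union $\bigcup_k\N_k$ with $\alpha^*$-trees as above, and that the predicates in part 3 still have size $\geq\beth_\omega(\theta)$. Include $C$ in the data. Let $\sigma=(2^\theta)^+$, and let $M_k$ be the Skolem hull in $H(\chi)$ of the data and $\sigma^{+k}+1$.

A \emph{node} is a sequence $(\fB_0,\dots,\fB_{n-1})$ as in the definition of a tower, whose models contain $\langle M_k:k<\omega\rangle$ and have sizes in $[\sigma,\sigma^{+\omega})$. Complete it to a tower with top $M_{k+1}$, where $|\fB_{n-1}|=\sigma^{+k}$, or with top $M_0$ if $n=0$. When a node is extended, the top grows and old points keep their colours.

For every $\rho\leq\sigma$ and $k<\omega$ there is a tree of at most $\sigma$ nodes, of rank $\geq\rho$, using only models of size $\geq\sigma^{+k}$. At limit $\rho$ take a union. For $\rho+1$, take a tree for $\rho$ and $k+1$, and put in front of each node one fixed model of size $\sigma^{+k}$ having all models of that tree as elements.

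Fix a tree of rank $\geq\sigma$. To each node attach an elementary substructure of $\N$ of size $\theta$ inside its top. It should contain $C$, the structure attached to the preceding node, $\theta$ points of each available colour in each large predicate, and the witnesses described below. There are at most $2^\theta$ isomorphism types over $C$ of the resulting finite chains of coloured structures. So the tree of these types is ill-founded. Let $\N^*$ be the union along a branch. Parts 1--3 follow.

For part 4, close each attached structure under the witnesses $c'$ of Lemma \ref{label}. Then $B'^*\prec W_{I^*}$ by the Tarski--Vaught test.

For fullness, let $p$ be stationary over $e$, and consider a tower that is long enough to carry the colours of a free realization. Given any $\theta$ coordinates, put in front of the tower a model of size $\theta$ containing them and $e$. The label in the longer tower records whether a tuple is a free realization of $p$ whose new coordinates are those outside this model. By Lemma \ref{label}, $B'$ contains such a tuple. So we can put in the attached structure $\theta$ free realizations from $B'$ with pairwise disjoint new coordinates. In $\N^*$, one of them avoids the coordinates of any given set of size $<\theta$.
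\end{proof}

\section{The transfer}\label{strans}

Let $\kappa_0<\kappa_1<\cdots$ be the first uncountable cardinals closed under $\theta\mapsto\theta^\#$. They have cofinality $\omega$, and $\kappa=\sup_n\kappa_n<\bo$. Let $\Omega$ be a beth fixed point above all cardinals under discussion, and put $\M=\Phi(\Omega)$. A map between subsets of $\M$ is \emph{extendable} if it extends to an automorphism. Subsets $J^0,\dots,J^{n-1}$ of $J$ are \emph{$\mu$-independent} if all $2^n$ Boolean cells have size $\mu$.

\begin{lemma}\label{local}
Let $J^0,\dots,J^{n-1}\subseteq J$ have cells of size $\geq\theta^\#$. Let $g$ be an automorphism of $\Phi(J)$ preserving each $\Phi(J^i)$, and let $C\in[J]^{\leq\theta}$. Let $I^0,\dots,I^n\subseteq I$ be $\mu$-independent, with $\mu>\theta$, $C\subseteq I^n$, and $I^i\cap C=J^i\cap C$ for $i<n$. Then some automorphism $g'$ of $\Phi(I)$ preserves every $\Phi(I^i)$, is the identity on $\Phi(I^i)$ whenever $g$ is the identity on $\Phi(J^i)$, and satisfies $g'x=gx$ whenever $x,gx\in\Phi(C)$.
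\end{lemma}
\begin{proof}
Lemma \ref{extract} gives an automorphism $g^*$ of $W_{J^*}$. By a lift, identify $J^*$ with $L\times D(\mathbb Q)$ and $J^{i*}$ with $L^i\times D(\mathbb Q)$, where the $L^i\subseteq L$ are $\theta$-independent. Apply Lemma \ref{words} to $Q(V)=\Phi(L\times D(V))$. We get an automorphism of the blueprint $Q$ that agrees with $g^*$ on $Q(\emptyset)$. Being given by words in $g^*$, it preserves each $\Phi(L^i\times D(Z))$, and is the identity there when $g^*$ is. Evaluate it at $\mu+\mu$, where it also preserves $Q(\mu)$. Transport the result to $I$ by a lift that undoes the first one on $C$.
\end{proof}

\begin{proposition}\label{normal}
Let $I^0,\dots,I^{n-1}\subseteq I$ be $\mu$-independent, with $\mu\geq\kappa_0$. Let $g_i$ be automorphisms of the $\Phi(I^i)$ which preserve the models $\Phi(I^i\cap I^j)$ and agree on them. Then the $g_i$ extend to a single automorphism of $\Phi(I)$.
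\end{proposition}
\begin{proof}
For $\mu>\kappa_0$, use induction along a filtration of $I$, treating the part already done as one more independent set. So let $\mu=\kappa_0$, and call sets of size $<\kappa_0$ small.

We correct one $i$ at a time. It then suffices to treat an automorphism $g$ of $\Phi(J)$, where $J=I^i$, which preserves each $\Phi(J\cap I^j)$ and is the identity on it for $j<i$. Call an automorphism of $\Phi(I)$ \emph{admissible} if it preserves each $\Phi(I^j)$ and is the identity on it for $j<i$. We need an admissible extension of $g$. By Lemma \ref{local}, $g|\Phi(S)$ has one for each small $S\subseteq J$.

\emph{Claim.} Let $|C|\leq\theta$, and let $S\subseteq J$ be small, contain $C\cap J$, and meet each cell of $J$ in at least $\theta^{\#\#}$ points. If $h$ is admissible and is the identity on $\Phi(S)$, then some admissible $h'$ is the identity on $\Phi(J)$ and agrees with $h$ on $\Phi(C)$.

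Choose $C^+\supseteq C$ of size $\theta$ with $h\Phi(C)\subseteq\Phi(C^+)$. Choose $S'\subseteq J$ containing $C^+\cap J$, meeting each cell of $J$ in $\theta^\#$ points, with $h\Phi(S')=\Phi(S')$. Apply Lemma \ref{local} to $h|\Phi(J)$ over $S'$, with $S$ as an additional set. In $I$, let the counterpart of $S$ contain $C$. We get an admissible $\tilde h$ which agrees with $h$ on $\Phi(S')$ and is the identity on $\Phi(C)$. Then $h\tilde h^{-1}$ is the identity on $\Phi(S')$ and agrees with $h$ on $\Phi(C)$. Apply Lemma \ref{local} to it over $C^+$, with the sets $I^j$ for $j\neq i$ and $S'$, and with $J$ as the counterpart of $S'$. This proves the claim.

Let $\mathcal F$ consist of the small partial maps $f$ such that $f\cup g|\Phi(S)$ has an admissible extension for every small $S\subseteq J$. It contains the empty map. Let $f\in\mathcal F$ have domain inside $\Phi(C)$. Choose $S$ as in the claim and an admissible $g_1\supseteq f\cup g|\Phi(S)$. Then $g_1|\Phi(C)\in\mathcal F$. Indeed, given $S_2\supseteq S$ and an admissible $g_2\supseteq g|\Phi(S_2)$, apply the claim to $h=g_2^{-1}g_1$ and take $g_2h'$. The same argument applies to inverses. As $\kappa_0$ has cofinality $\omega$, a back and forth of length $\omega$ finishes the proof.
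\end{proof}

Iterating the proposition along a filtration of $\Omega$, we obtain for $|I|\geq\kappa_0$:
\begin{quote}
(N1) Every isomorphism $\Phi(I)\to\Phi(I')$ is extendable.

(N2) Let $g$ be an automorphism of $\M$ over $\Phi(I)$, and let $|I_1|\leq|I|$. There is $I_2$ of size $|I|$ such that, for every $K$ disjoint from $I_2$, some automorphism over $\Phi(I\cup K)$ agrees with $g$ on $\Phi(I_1)$.
\end{quote}
In (N2), take $I_2\supseteq I\cup I_1$ with $g\Phi(I_2)=\Phi(I_2)$ and $|I_2\setminus I|=|I|$.

\begin{lemma}\label{cont}
Let $I$ be the union of a continuous chain $(I_\xi)$ with $\kappa_0\leq|I_\xi|=|I_{\xi+1}|$. An embedding $f:\Phi(I)\to\M$ is extendable if each $f|\Phi(I_\xi)$ is.
\end{lemma}
\begin{proof}
Let $\mu=|I|$, and let $K,K'$ be copies of $\mu$. If $X\subseteq Y$ are blueprints of size $\leq\mu$, then Lemma \ref{pad} and Theorem \ref{unique} give
\begin{equation}\label{absorb}
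YR[K+K']\cong XR[K+K']\quad\text{over }XR[K].
\end{equation}
Let $f$ map into $\Phi(J)$, with $|J|=\mu$. Write $X_I$ for the blueprint $Z\mapsto\Phi(I+Z)$. We build a continuous chain of blueprints $Y_\xi\supseteq X_J$ of size $\mu$, with increasing embeddings $f_\xi:X_{I_\xi}\to Y_\xi$ that agree with $f$ in sort $0$.

Let $\Lambda\subseteq\Omega$ lie above $I\cup J$ and have size $\beth_{(2^\mu)^+}$. By (\ref{absorb}), embed $Y_\xi(\Lambda)$ in $\M$ so that $f_\xi$ becomes the inclusion of $\Phi(I_\xi\cup\Lambda)$. Then $f|\Phi(I_{\xi+1})$ becomes an embedding $f'$ over $\Phi(I_\xi)$. It is extendable, because the induced embedding of $\Phi(J)$ is extendable, by (\ref{absorb}) for $X_J$ and (N1). By (N2), after removing $\mu$ points from $\Lambda$, the map $f'$ extends to an automorphism over $\Phi(I_\xi\cup\Lambda)$.

We now have embeddings of $Y_\xi(\Lambda)$ and $X_{I_{\xi+1}}(\Lambda)$ in $\M$ which commute with $f_\xi$ and with $f$. Fact \ref{morley} gives $Y_{\xi+1}$ and $f_{\xi+1}$. For the first step, use in the same way $\Phi(J\cup\Lambda)$ and an automorphism extending $f|\Phi(I_0)$.

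In the end $X_I$ and $X_J$ both embed in one $Y$. Two applications of (\ref{absorb}) extend $f$ to an isomorphism $\Phi(I+R(K+K'))\to\Phi(J+R(K+K'))$. Apply (N1).
\end{proof}

\begin{lemma}\label{realize}
Let $B$ be a submodel of $\M$ with $|B|\geq\theta^\#$, where $\theta\geq\kappa_0$. Let $P\in[B]^{<\theta}$. Then every tuple $d\in\M$ is conjugate over $P$ to a tuple of $B$.
\end{lemma}
\begin{proof}
Take $\Phi(I)\supseteq Bd$ with $\theta^\#$ coordinates not used by $B$. Apply Lemma \ref{extract} over $Pd$. The pair $(B^*,W_{I^*})$ is $\theta$-full, so it is isomorphic to a pair $(W_J,W_{J\cup K})$. Using a lift, we get an automorphism $r$ of $\Phi(I^*)$ over $P$ with $rd\in B^*$. The tuple $rd$ lies in a stage. The embedding of this stage into $\N$ extends by a lift to $\Phi(I^*)\to\M$. It fixes $Pd$ and sends $rd$ into $B$. Apply (N1).
\end{proof}

Let $(\mathrm T_\nu)$ say that every embedding into $\M$ of a submodel of $\M$ of size $\nu$ is extendable.

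\begin{proposition}\label{Tbase}
$(\mathrm T_{\kappa_l})$ holds for every $l\geq1$.
\end{proposition}
\begin{proof}
Let $B$ be embedded in $Y=\Phi(I)$ and in $Y'=\Phi(I')$, all of size $\kappa_l$, with $\kappa_l$ unused coordinates on each side. It suffices to find extendable embeddings of $Y$ and $Y'$ in $\M$ that agree on $B$.

Write $\N=(B,Y,Y')$ as the union of an elementary chain $(\N_n)_{n<\omega}$. Let $|\N_n|=2^{\rho_n}$, where $\rho_0\geq\kappa_0$ and $\rho_{n+1}\geq|\N_n|^\#$. Require that $\N_n$ realize each type of a $\rho_n$-sequence over $\rho_n$ of its points that is realized in $\N$. An \emph{amalgam of $\N_n$} is a pair of extendable embeddings of $Y_n$ and $Y_n'$ that agree on $B_n$. We suppress the embeddings. The amalgam is \emph{free} if, for all $S\subseteq Y_n$ and $S'\subseteq Y'_n$ of size $\leq\rho_n$, the set $S$ is the union of an $\omega$-chain of sets each of which is moved into $B_n$ by an automorphism over $S'$.

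\emph{Each $\N_n$ has an amalgam whose restrictions to all $\N_m$, $m\leq n$, are free.} Apply Lemma \ref{extract} over $\N_n$ with $\theta=|\N_n|^+$. By Theorem \ref{unique} we may identify $B^*$, $Y^*$, $Y'^*$ with $W_J$, $W_{J\cup K}$, $W_{J\cup K'}$, for disjoint $J,K,K'\subseteq\Omega$. Given $S,S'$ in $\N_m$, a lift $r$ fixes $S'$ and moves $S$ into $B^*$. Let $S_k$ be the part of $S$ sent into stage $k$. This stage embeds in $\N$ over $\N_n$. So $rS_k$ has a copy in $B_m$ with the same terms in $Y'^*$ and the same order type over the coordinates of $S'$. By a lift and (N1), the two are conjugate over $S'$.

\emph{Two free amalgams of $\N_{n+1}$ are conjugate on $\N_n$.} Closing off in $\omega$ steps, find $\N'\prec\N_{n+1}$ containing $\N_n$, and countably many automorphisms of $\M$, with the following property. For each of the two amalgams, every tuple of $Y\cap\N'$ is moved into $B\cap\N'$, over any given tuple of $Y'\cap\N'$, by one of these automorphisms. We may assume that $\N'$, $B\cap\N'$ and the sets of unused coordinates in $\N'$ have size $\rho_{n+1}$.

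Take $\Phi(J)$ containing both images of $\N'$ and invariant under these automorphisms. Apply Lemma \ref{extract} to the whole configuration, over $\N_n$ and its images. We get two squares $B^*\subseteq Y^*,Y'^*\subseteq W_{J^*}$ in $\W$. The automorphisms show that both are free. After we enlarge $J^*$, both are full. By Theorem \ref{unique}, an automorphism of $W_{J^*}$ takes one square to the other. Transport it to $\M$ by a lift and use (N1).

It follows that, after successive conjugations, we have a coherent sequence of amalgams of the $\N_n$. Their union embeds $Y$ and $Y'$ in $\M$ over $B$. Both embeddings are extendable by Lemma \ref{cont}.
\end{proof}

We next compare orbits in $\M$ with types in $\Theta(\Omega)\in\B$, whose sort $0$ is $\M$.

\begin{lemma}\label{orbit}
Let $|I|\geq\kappa_0$. Tuples $c,c'\in\M$ are conjugate over $\Phi(I)$ if and only if they have the same type over $\Theta(I)$.
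\end{lemma}
\begin{proof}
If the types agree, apply Theorem \ref{unique} to a pair $(\Theta(I),\Theta(I'))$ and then (N1).

Conversely, by (N2) some automorphism $g$ over $\Phi(I\cup K)$ sends $c$ to $c'$, where $|K|=\bo$. Let $e\in\Theta(I)$, and choose a finite $\bar d\subseteq D(\Omega)$ with $c,c',e\in X=U[\bar d]$. There is a copy of $K$ in $D(I\cup K)$ above $\bar d$. This gives an embedding $i:X(K)\to\M$ which sends all copies of $e$ into $\Phi(I\cup K)$. Apply Fact \ref{morley} to $gi$ and $i$. We get two embeddings of $X$ in one blueprint, sending $ce$ and $c'e$ to the same tuple.
\end{proof}

A stationary $1$-type $p$ of sort $0$ over $e$ is \emph{minimal} if it is nonalgebraic and, for every model $M\ni e$, each realization of $p|e$ outside $M$ realizes $p|M$. There is such a type in $\B$. Otherwise each formula with a realization outside $U$ would split into two such formulas, and $U$ would not be good.

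\begin{lemma}\label{prime}
Let $p$ be minimal over $e\in M$, where $M\in\B$ is countable. Let $b\notin M$ have sort $0$. Then the prime model over $Mb$ realizes $p|M$.
\end{lemma}
\begin{proof}
We may assume that $M=\Theta(\emptyset)$ and that $q=\tp(b/M)$ is stationary over $e$. Take disjoint sets $I_0$ and $\Lambda$ of sizes $\kappa_0$ and $\kappa$. For $w\in\Lambda$ let $b_w\in\Theta(\{w\})$ realize $q$. We define $M_s\subseteq\Theta(s)$ for finite $s\subseteq I_0\cup\Lambda$. Let $M_s=\Theta(s)$ for $s\subseteq I_0$, and let $M_{\{w\}}$ be prime over $Mb_w$. Treat the other $s$ along a well-ordering that extends inclusion, maintaining:
\begin{quote}
$(\dagger)$ For any index $w$ and finitely many tuples $a_t\in M_t$, there are $a_t'\in M_{t\setminus\{w\}}$ with the same joint type and with $a'_t=a_t$ when $w\notin t$.
\end{quote}
At the start $(\dagger)$ holds because the cubes $(\Theta(t))$ are free for every ordering.

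At step $s$, the set $\partial_s=\bigcup_{t\subsetneq s}M_t$ is a free boundary by $(\dagger)$, so it is good. Let $M_s$ be prime over it. By $(\dagger)$, any tuple from the earlier models can be reflected into $\partial_s$ over a given tuple of $\partial_s$. So a formula isolating a type over $\partial_s$ isolates a type over all earlier models. To extend $(\dagger)$ to $a_s\in M_s$, reflect the other tuples together with the parameters of a formula isolating $a_s$. If $w\notin s$, keep $a_s$. If $w\in s$, solve the reflected formula in $M_{s\setminus\{w\}}$.

The sort $0$ of $\bigcup_sM_s$ is a submodel of $\M$ of size $\kappa$ containing $\Phi(I_0)$. By Lemmas \ref{realize} and \ref{orbit}, it contains some $c$ realizing $p|\Theta(I_0)$. Take $s$ minimal with $c\in M_s$, take $w\in s\cap\Lambda$, and put $M'=M_{s\setminus\{w\}}$. Then $c$ realizes $p|M'$ and $b_w$ realizes $q|M'$.

By $(\dagger)$, $M_{\{w\}}$ is atomic over $M'b_w$, and each further $M_t$ with $w\in t\subseteq s$ is atomic over $M'$ and the preceding ones. So $M_s$ is prime over $M'b_w$. Finally, $M'b_w$ is isomorphic to $Mb$ over $e$.
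\end{proof}

\begin{lemma}\label{common}
Let $|I|\geq\kappa$ and let $p$ be minimal over $e\in\Theta(I)$. Every submodel $N$ of $\M$ properly containing $\Phi(I)$ realizes $p|\Theta(I)$.
\end{lemma}
\begin{proof}
Let $b\in N\setminus\Phi(I)$. Enlarge $e$ so that $\tp(b/\Theta(I))$ is stationary over it. Take a countable model $M\ni e$ inside $\Theta(I_0)$, where $I_0\in[I]^{\kappa_0}$. By Lemma \ref{prime}, some $c\in\M\setminus M$ realizes $p|M$ and has its type over $Mb$ isolated over $ab$, for some $a\in M$. By Lemmas \ref{realize} and \ref{orbit}, we may take $c\in N$.

If $c$ were in $\Theta(I)$, then an element of $M$ with the same type over $ae$ would have the same type over $ab$, contradicting isolation. So $c\notin\Theta(I)$, and $c$ realizes $p|\Theta(I)$ by minimality.
\end{proof}

\begin{theorem}\label{inside}
For every $\mu\geq\kappa$, each submodel of $\M$ of size $\mu$ is isomorphic to $\Phi(\mu)$, and $(\mathrm T_\mu)$ holds.
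\end{theorem}
\begin{proof}
By Proposition \ref{Tbase}, Lemma \ref{cont} and induction, every embedding of $\Phi(I)$ with $|I|\geq\kappa_1$ is extendable. So the second assertion follows from the first, which we prove by induction on $\mu$. Let $N$ be a submodel of size $\mu$. Let $\nu$ range over $\kappa_1,\kappa_2,\dots$ if $\mu=\kappa$, and over $[\kappa,\mu)$ otherwise. Then $(\mathrm T_\nu)$ holds.

Let $P\subseteq N$ and $Q\supsetneq P$ be submodels of $\M$ of size $\nu$. Some element of $Q\setminus P$ is conjugate over $P$ to an element of $N$. For $\mu=\kappa$ this is Lemma \ref{realize}. For $\mu>\kappa$ we may assume $P=\Phi(I)$, and then Lemmas \ref{common} and \ref{orbit} apply to $Q$ and $N$.

It follows that $Q$ embeds in $N$ over $P$. To see this, try to build continuous chains $P_i\subseteq N$ and $Q_i$, for $i<\nu^+$, of models of size $\nu$, with increasing embeddings $f_i:P_i\to Q_i$. Start from $P\subseteq Q$. By $(\mathrm T_\nu)$, each $Q_i$ embeds in $\M$ so that $f_i$ becomes the inclusion. If $f_i$ is onto, we are done. Otherwise the preceding paragraph lets us put an element of $Q_i\setminus f_iP_i$ into the range of $f_{i+1}$. This cannot happen for all $i$, since $Q_i\cap\bigcup_jf_jP_j=f_iP_i$ on a club.

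A back and forth through smaller submodels now shows that any two submodels of size $\mu$ are isomorphic.
\end{proof}

It remains to embed arbitrary large models in $\M$.

\begin{lemma}\label{embed}
If $N\in\K$ and $|N|\geq\bo$, then every submodel $C$ of $N$ of size $\kappa$ embeds in $\M$.
\end{lemma}
\begin{proof}
Choose a submodel $N_1\supseteq C$ of size $\mu=\kappa^\#$, and an $\omega_1$-tree over $N_1$ in a Skolemization of $N$. A \emph{condition} is a set of nodes of one length whose last entries are unbounded in $\omega_1$. It is stronger than another if each of its nodes extends or equals a node of the other. Any condition can be strengthened to a longer one, and to one lying in a single piece of a given countable partition of $ds(\omega_1)$. There are only $2^{\aleph_1}$ such partitions.

Let $G\subseteq\mathbb P$ be generic for the collapse of $2^{\aleph_1}$ to $\omega$. In $V[G]$, some sequence of conditions meets all these dense sets. It decides every formula over $N_1$ on the sets $H_\eta$, and it chooses a disjunct for each instance of a countable disjunction of the fragment. So it defines a blueprint $X$ with $N_1\subseteq X(\emptyset)$.

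In $V[G]$ property (E) still holds, with the same $\Phi$, $\alpha^*$ and $\kappa$. There $XR[\mu]\cong\Theta(\mu)$ by Theorem \ref{unique}, so $N_1$ embeds in $\M$. By Theorem \ref{inside}, there is an isomorphism $N_1\to\Phi(\mu)$ in $V[G]$. Let $\dot h$ be a name for one.

Now work in $V$. Let $\N$ consist of $N_1$, $\Phi(\mu)$ and the partial maps $h_r=\{(x,y):r\Vdash\dot h(x)=y\}$ for $r\in\mathbb P$. Apply parts 1--3 of Lemma \ref{extract} over $C$, with $\theta=\kappa$. In $V[G]$, the map $\bigcup_{r\in G}h_r^*$ is an isomorphism from the cube $N_1^*$ onto some $W_J$, with $J$ balanced of size $\kappa$. Satisfaction in $L_{\infty,\omega}$ is absolute and $\kappa$ is preserved. So $N_1^*$ is a $\kappa$-full model of $\W$ in $V$. By Theorems \ref{Wexc} and \ref{unique}, $N_1^*\cong W_J$ in $V$. This embeds $C$ in $\M$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainA} and \ref{mainB}]
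By Corollary \ref{getE}, (E) follows from eventual categoricity, and, given the diamonds, from categoricity in one $\lambda\geq\bo$.

Assume (E), and let $N\in\K$ have size $\mu\geq\bo$. We show by induction on its size that every submodel of $N$ of size $\geq\kappa$ embeds in $\M$. Lemma \ref{embed} starts the induction. A larger submodel is the union of a continuous chain of smaller ones, and by $(\mathrm T_\nu)$ their embeddings can be made coherent. So $N$ embeds in $\M$, and $N\cong\Phi(\mu)$ by Theorem \ref{inside}. Amalgamation follows from $(\mathrm T_\mu)$.
\end{proof}

\section{Concluding Remarks}

The class of Fact \ref{oa2} shows that some use of definability is unavoidable. Ours is that the countable models form an analytic class. This gives the countable bound $\alpha^*$ in Lemma \ref{label}, and it allows the passage to a forcing extension in Lemma \ref{embed}.

By Theorem \ref{mainA}, Conjecture \ref{conj} cannot be refuted in ZFC, if ZFC is consistent. By Theorem \ref{mainB}, a proof in ZFC would need only a positive answer to the following question about countable objects.

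\begin{problem}
Does the conclusion of Lemma \ref{amalg} follow in ZFC from categoricity in a single $\lambda\geq\bo$?
\end{problem}

\end{document}
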